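# Counting perfect matchings of planar graphs without subtraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuo's condensation for bipartite planar graphs gives recurrences that use only addition, multiplication and division. Its extension to arbitrary planar graphs, due to Kuo and Ciucu, is a Pfaffian identity and contains minus signs, as does Kasteleyn's formula. Valiant proved that the minus signs cannot be removed at polynomial cost if division is forbidden. Fomin, Grigoriev and Koshevoy asked whether they can be removed when division is allowed. We prove that they can: the perfect matching polynomial of every planar graph has a subtraction-free circuit of polynomial size. The same follows for the planar Ising model with couplings of arbitrary signs.

## 1. Introduction

For a graph $G$ with indeterminate edge weights $w_e$, let $\mathrm M(G)$ be the sum of the weights of its perfect matchings. Suppose $G$ is plane, bipartite and balanced, and $a,b,c,d$ are vertices of alternating colors in cyclic order on a face. Kuo [14] showed that

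$$\mathrm M(G)\,\mathrm M(G\setminus\{a,b,c,d\})=\mathrm M(G\setminus\{a,b\})\,\mathrm M(G\setminus\{c,d\})+\mathrm M(G\setminus\{a,d\})\,\mathrm M(G\setminus\{b,c\}).\tag{1.1}$$

Solved for $\mathrm M(G)$, this recurrence involves no subtraction. The same holds for domino shuffling [17], which evaluates arbitrarily weighted Aztec diamonds in polynomially many steps. Such computations make positivity evident, and they never suffer from cancellation.

For non-bipartite graphs, (1.1) acquires a negative term [15]. Ciucu [3] proved the general identity

$$\mathrm M(G)^{k-1}\,\mathrm M(G\setminus\{a_1,\dots,a_{2k}\})=\operatorname{Pf}\big[\mathrm M(G\setminus\{a_i,a_j\})\big]_{1\le i<j\le 2k}\tag{1.2}$$

for vertices in cyclic order on a face. Both (1.2) and Kasteleyn's formula [12] express a positive quantity as an alternating sum, and one would like to know whether this is unavoidable.

Valiant [19] showed that for a triangular grid with $n$ vertices, computing $\mathrm M(G)$ by additions and multiplications takes $2^{\Omega(\sqrt n)}$ steps. Fomin, Grigoriev and Koshevoy [9] allowed division as well. They gave polynomial algorithms for spanning trees and, extending work of Koev [13], for Schur functions. They left open whether Valiant's polynomial has such an algorithm, and thus whether his gap comes from the lack of subtraction or from the lack of division.

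We settle this question for all planar graphs. The result is stated in Section 2 and proved in Sections 3–6.

## 2. The subtraction-free computation

A *subtraction-free circuit* starts from the variables and the constant $1$. Each gate adds, multiplies or divides two earlier values. Its size is the number of gates.

**Theorem 2.1.** *There is an absolute constant $c$ such that, for every simple planar graph $G$ on $n$ vertices having a perfect matching, the polynomial $\mathrm M(G)$ is computed exactly by a subtraction-free circuit of size at most $n^c$.*

**Corollary 2.2.** *The following have subtraction-free circuits of polynomial size:*

(a) *Valiant's polynomial, and every nonzero Pfaffian in* (1.2), *as a function of the edge weights;*

(b) *the Ising partition function $\sum_{\sigma\in\{\pm1\}^V}\prod_{uv:\,\sigma_u\ne\sigma_v}w_{uv}$ of a planar graph;*

(c) *the monomer-dimer polynomial of a planar graph with weighted monomers allowed on one face, if it is nonzero.*

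*Proof.* Part (a) is immediate. Part (b) follows from Fisher's correspondence [8], which writes the partition function as a monomial times $\mathrm M(G')$, for a planar graph $G'$ of linear size with monomial weights. For (c), join the vertices of the face to the chain of triangles in the proof of Lemma 4.2. □

**Remark 1.** We regard a subtraction-free circuit for $b-a$ as a proof that $a\le b$, and we prove $\mathrm M(G)\ge0$ in this sense. Section 4 treats weights of moderate size, and it is where planarity forces positivity. Section 5 rescales arbitrary weights so that heavy edges form nested clusters of odd size. Section 6 removes these clusters one scale at a time by an exact Pfaffian identity. The resulting exponent $c$ is large, and we do not estimate it.

## 3. Inequalities with certificates

Let $n=2h\ge4$. "Polynomial" means bounded by $n^{O(1)}$. The letters $\varepsilon,\eta$ denote constants $2^{-k}$, and $C,\Lambda$ constants $2^k$, with $k$ polynomial. The letter $N$ denotes polynomially bounded integers.

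Call a rational function *available* if it is zero or is computed by the circuit under construction. **We write $a\le b$ to mean that $b-a$ is available.** To deduce an inequality is to obtain it with polynomially many additional gates. Identities cost nothing. Ordinary inequalities occur only where we speak of real numbers or integers.

Write $a\lesssim b$ if $a\le Cb$, write $|a|\le b$ if $-b\le a\le b$, and call $a$ *bounded* if $|a|\lesssim1$. We write $a\equiv b \pmod\theta$ if $|a-b|\lesssim\theta$. An inequality holds *mod $\theta$* if it holds after adding $\Lambda\theta$ to its larger side. Put
$$a\wedge b=\frac{ab}{a+b},\qquad p(a,b)=\frac a{a+b}.$$

Inequalities can be added, chained, and multiplied or divided by nonzero available functions. Moreover, $|a|\le A$ and $|b|\le B$ give $|ab|\le AB$, because
$$2(AB-ab)=(A-a)(B+b)+(A+a)(B-b).$$
Majorants are used in a similar way in [11].

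Call a polynomial *small* if it has a $(+,-,\times)$-circuit of polynomial size and formal degree, with rational constants of polynomial length. By induction over the gates, a small polynomial is bounded on bounded arguments, and it preserves congruences between them. Determinants and Pfaffians are small [16]. By interpolation, so are the coefficients of a small polynomial with respect to one or two variables. By Kasteleyn's theorem [12], a planar graph has an orientation whose weighted skew adjacency matrix $K$ satisfies $\operatorname{Pf}K=\mathrm M(G)$. So $\mathrm M(G)$ is small.

A *bit* is a function $b$ with $0\le b\le1$. We put $\bar b=1-b$ and call $b\bar b$ the *defect* of $b$.

**Lemma 3.1.** (a) *If $a,b\ge0$, then $(a-b)^2+\varepsilon ab\ge0$. Hence $y^2\ge-\varepsilon$ for every bounded $y$ and every $\varepsilon$.*

(b) *If $|y|\le2$, there is a bit $b=[y]_\varepsilon$ with $\bar by\le\varepsilon$ and $-by\le\varepsilon$.*

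*Proof.* (a) This is the classical doubling trick. We have
$$(a-b)^2+\varepsilon ab=\frac{\big[(a^2-b^2)^2+2\varepsilon a^2b^2\big]+\varepsilon(2-\varepsilon)a^2b^2}{a^2+b^2+(2-\varepsilon)ab},$$
which reduces $\varepsilon$ to $2\varepsilon$. The case $\varepsilon=2$ is clear. For the second claim, write $y$ as the difference of $(C+y)/2$ and $(C-y)/2$.

(b) Let $\nu\ge6/\varepsilon$ be a power of $2$, put $\rho=(3-y)/(3+y)$, and let $b=1/(1+\rho^\nu)$. The functions $T_j=1-\rho^j-j\rho^j(1-\rho)$ satisfy
$$T_1=(1-\rho)^2,\qquad T_{2j}=2\rho^jT_j+(1-\rho^j)^2.$$
By (a), $x\le1+x^2$ and $(1-x)^2\ge-\eta(1+x^2)$ for $x\ge0$. So $T_j\ge-j^3\eta(1+\rho^j)$ for $j=1,2,4,\dots,\nu$. With $\eta=\nu^{-3}$ this gives $\nu\rho^\nu(1-\rho)\le2$, hence $\bar by\le6/\nu$. The other inequality is symmetric. □

A *log* is the base 2 logarithm of a nonzero available function. Logs can be added and subtracted. For logs, $\max$ and $\min$ denote the operations induced by $+$ and $\wedge$, and $|\alpha|=\max(\alpha,-\alpha)$. We write $\alpha\preceq\beta$ if $2^\alpha\lesssim2^\beta$, and call the logarithm of the implied constant the *error*.

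**Lemma 3.2.** *Let $F,F'$ be formed from a bounded number of variables by a bounded number of maxima, minima, and linear combinations with polynomially bounded integer coefficients. Suppose $F'\le0$ implies $F\le0$ for real arguments. Then $F\preceq N\max(F',0)$ for logs. In particular, $F'\preceq0$ gives $F\preceq0$.*

*Proof.* The real functions $F$ and $\max(F',0)$ are linear on the cones of a common fan whose generators are polynomially bounded integer vectors. Checking the generators gives $F-N\max(F',0)\le0$ for some $N$.

On logs this expression equals $\log(P/Q)$, where $P,Q$ are polynomials with nonnegative integer coefficients. They have boundedly many variables and polynomial degree. The real inequality says that each monomial $\mu$ of $P$ lies in the Newton polytope of $Q$. By Carathéodory's theorem and Cramer's rule, $\mu^j$ is a monomial of $Q^j$ for some polynomial $j$. Then $Q^j-\mu^j$ has polynomially many terms, all positive. Dividing it by $\sum_iQ^i\mu^{j-1-i}$ gives $\mu\le Q$. Hence $P\lesssim Q$. □

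We use this lemma freely, combining several hypotheses by a maximum. For polynomially many terms we use
$$\min(\beta,\max_i\alpha_i)\preceq\max_i\min(\beta,\alpha_i)\tag{3.1}$$
and its dual; both follow from $b\wedge\sum a_i\le\sum(b\wedge a_i)$. In particular, if each $F_i'\le0$ implies $F\le0$ as in Lemma 3.2, then $\min_iF_i'\preceq0$ gives $F\preceq0$.

**Lemma 3.3 (pigeonhole principle).** *Let $a_{i\sigma}$ be nonzero available functions, for $i\le r$ and $\sigma\le r+1$. If $a_{i\sigma}\wedge a_{i\sigma'}\lesssim1$ whenever $\sigma\ne\sigma'$, then $\bigwedge_\sigma\sum_ia_{i\sigma}\lesssim1$.*

*Proof.* Put $c_{i\sigma}=p(a_{i\sigma},\Lambda)$, so that $c_{i\sigma}c_{i\sigma'}\le(a_{i\sigma}\wedge a_{i\sigma'})/\Lambda$. Telescoping $1-\prod_\sigma\bar c_{i\sigma}$ gives, for large $\Lambda$,
$$\sum_\sigma c_{i\sigma}\le1+\sum_{\sigma<\sigma'}c_{i\sigma}c_{i\sigma'}\le1+\frac1{2r}.$$
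With $A_\sigma=\sum_ia_{i\sigma}$ we get $\sum_\sigma p(A_\sigma,\Lambda)\le r+\frac12$. Therefore $\sum_\sigma\Lambda/A_\sigma\ge\frac12$. □

We run Boolean circuits on bits, reading NOT as $\bar b$ and AND as the product. The *falsity* of a clause is the product of the complements of its literals.

Call a statement *feasible* if it is provable in Buss's theory $S^1_2$. This theory has the polynomial-time functions and induction of polynomial length on NP predicates. In particular, it can maximize a polynomially bounded quantity over an NP family. We use the following theorem of Buss and Cook [2, 4]. Suppose it is feasible that every input satisfying a polynomial-time hypothesis has an output satisfying a polynomial-time conclusion. Then such an output is computed by Boolean circuits of polynomial size, and the conclusion has polynomial-size extended resolution derivations from the hypothesis.

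Apart from Lemma 5.2, the feasible statements we need are the textbook properties of sorting, counting, connected components and shortest paths.

**Lemma 3.4.** *Suppose the defects of the inputs and the falsities of the hypotheses are $\lesssim\theta$. Then so are the defects of all gates and the falsities of all feasible conclusions.*

*Proof.* The defect of $ab$ is at most $a\bar a+b\bar b$. The same bound holds for the falsities of the three clauses defining this gate. If $f$ is the falsity of a resolvent on $b$, then $f=fb+f\bar b$ is at most the sum of the falsities of the two premises. So the constant at most doubles at each step. □

## 4. Bounded weights

Write $\mathrm M(G;x)$ for the value of $\mathrm M(G)$ at the weights $x$.

**Proposition 4.1.** *If $G$ is planar and the $x_e\ge0$ are bounded, then $\mathrm M(G;x)\ge-\varepsilon$ for every $\varepsilon$.*

We need two lemmas. Let
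$$F(u)=\sum_\mu\prod_{e\in\mu}u_e\prod_{e\notin\mu}(1-u_e),$$
where $\mu$ runs over the perfect matchings of $G$.

**Lemma 4.2.** *The polynomial $F$ is small. If the $u_e$ are bits with defects $\lesssim\theta$, then $F(u)\ge0$ mod $\theta$.*

*Proof.* Order the edges so that each lies on the outer face of the graph formed by it and the later edges. Define $F_k$ like $F$, but cut each of the first $k$ edges into two halves. Each half is independently used (weight $u_e$) or unused (weight $\bar u_e$), and each vertex must still be covered exactly once. Then $F_0=F$. The last $F_k$ is a product over the vertices of available sums.

If $e$ is the $k$th edge, then
$$F_{k-1}-F_k=u_e\bar u_e\,(F^{11}+F^{00}-F^{01}-F^{10}),$$
where the superscripts fix the states of the two halves of $e$. So it suffices to show that $F_k$ is small, even with independent weights on the halves. We realize it by a planar graph; compare the boundary monomer formula of [10].

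Replace each uncut edge by a path with weights $u_e,\bar u_e,1$. Next take a row of disjoint triangles, consecutive ones joined by disjoint edges, all of weight $1$. In each triangle choose as *terminal* a vertex that is on no joining edge. After deleting any set of terminals, this chain has exactly one perfect matching if an even number of vertices remain.

The tips of all half-edges lie on the outer face. Give each half-edge weight $u_e$, and join its tip to its own terminal by an edge of weight $\bar u_e$. This can be done without crossings. Choose the length of the chain so that the total number of vertices is even. The matching polynomial of the resulting graph is $F_k$. □

We also use binary arithmetic on bits, as in [1]. The defining identity of a full adder holds on $\{0,1\}^3$, so it holds modulo the defects of its three inputs. Hence sums and products of binary numbers $\sum2^ia_i$ are congruent to the binary numbers that the school algorithms compute. So a small polynomial with integer constants, evaluated on binary fractions, is congruent to a difference of two binary fractions of polynomial length.

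For $j$-digit binary integers $A,A'$, the top carry $c$ of $A+(2^j-1-A')$ satisfies
$$c(A-A')\ge c,\qquad \bar c(A-A')\le0\tag{4.1}$$
modulo the defects of the digits.

Digits are discontinuous, so we use several shifted grids, as in the averaging device of [6].

**Lemma 4.3.** *Let $0\le u_e\le1-2^{-k}$ for $e\le r$, with $k$ polynomial. There are $r+1$ vectors of $k$-digit binary fractions, each within $2^{2-k}$ of $u$, whose total defects $\theta_\sigma$ satisfy $\bigwedge_\sigma\theta_\sigma\le\varepsilon$.*

*Proof.* Fix $e$, and for $0\le\sigma\le r$ put $\alpha=\sigma/(r+1)$. Define
$$v_0=u_e+\alpha2^{-k},\qquad b_i=[2v_{i-1}-1]_\eta,\qquad v_i=2v_{i-1}-b_i .$$
By induction, $-2^i\eta\le v_i\le1+2^i\eta$. For small $\eta$, the fraction $\sum_{i\le k}2^{-i}b_i$ is therefore within $2^{2-k}$ of $u_e$.

The defect $d_i=b_i\bar b_i$ satisfies $|d_i(2v_{i-1}-1)|\le\eta$. Thus
$$d_i\,(2^ku_e+\alpha-A)\equiv0\pmod\eta,$$
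where $A$ is a binary integer whose nonconstant digits are $b_1,\dots,b_{i-1}$. Mark the data of a second shift by primes, with $\alpha>\alpha'$. Subtracting gives
$$d_id_j'\,\big(A-A'-(\alpha-\alpha')\big)\equiv0\pmod\eta.$$
Multiply by $c-\bar c$, with $c$ as in (4.1). Since $\frac1{r+1}\le\alpha-\alpha'\le\frac r{r+1}$, we get
$$d_id_j'\lesssim\eta+\sum_{l<i}d_ld_j'+\sum_{l<j}d_id_l'.$$
By induction on $i+j$, $d_id'_j\lesssim\eta$, with a constant independent of $\eta$. Take $\eta=\eta_1^2$. The total defects of coordinate $e$ under two different shifts then have $\wedge$ at most $\Lambda\eta_1$. Apply Lemma 3.3 to the defects divided by $\eta_1$, and take $\eta_1$ small. □

*Proof of Proposition 4.1.* We have $\mathrm M(G;x)=F(u)\prod_e(1+x_e)$, where $u_e=x_e/(1+x_e)$. For large $k$, replacing $u$ by any of the vectors of Lemma 4.3 changes $F$ by as little as we wish.

Work mod $\theta_\sigma$ and round the coordinates one at a time. Let $F^0,F^1$ be the values of $F$ with the current coordinate $u_e$ set to $0$ and $1$. By (4.1) there is a bit $c$ with $c(F^0-F^1)\ge0$ and $\bar c(F^1-F^0)\ge0$. As $F$ is affine in $u_e$, replacing $u_e$ by $c$ lowers it by
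$$c\bar u_e(F^0-F^1)+\bar cu_e(F^1-F^0)\ge0 .$$
At the end, Lemma 4.2 applies.

Hence $\mathrm M(G;x)\ge-\varepsilon/2-\Lambda\theta_\sigma$ for every $\sigma$. Average these inequalities with weights proportional to $1/\theta_\sigma$. This replaces $\theta_\sigma$ by $(r+1)\bigwedge_\sigma\theta_\sigma$, which is as small as we wish. □

We will need a lower bound in terms of an approximately specified matching. For bits $z_{le}$ with $l\le h$, the *matching clauses* say that exactly one $z_{le}$ is true for each $l$, and that exactly one $z_{le}$ with $v\in e$ is true for each vertex $v$.

**Corollary 4.4.** *Let $x_e\ge0$ and $c_1,\dots,c_h>0$ be bounded. For each of polynomially many $\sigma$, suppose we are given bits $z_{le}$ and a bounded $\varphi_\sigma>0$ such that:*

- *the defects of the $z_{le}$ and the falsities of the matching clauses are at most $\varphi_\sigma$;*
- *$z_{le}\le Cx_e/c_l+\varphi_\sigma$.*

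*If the mean of the $1/\varphi_\sigma$ is at least $2^{n^2+3}$, then $\mathrm M(G;x)\ge\prod_l(c_l/4C)-\varepsilon$ for every $\varepsilon$.*

*Proof.* Put $\zeta=2^{-n^2}$, $y_\sigma=(\zeta-\varphi_\sigma)/(\zeta+\varphi_\sigma)$ and $g_\sigma=[y_\sigma]_\eta$. Let $\omega_\sigma$ be weights proportional to $1/\varphi_\sigma$ with sum $1$. Since $g_\sigma\ge y_\sigma-\eta\ge1-2\varphi_\sigma/\zeta-\eta$, we have $\sum\omega_\sigma g_\sigma\ge\frac12$.

Fix $\sigma$ and work mod $\eta/g_\sigma$, so that $\varphi_\sigma\le\zeta$. Let $z^*=[2z-1]_\eta$. Each literal satisfies $b^*\le2bb^*$. So the falsity $f^*$ of a matching clause in the bits $z^*$ satisfies $f^*\le2^{n^2-1}\zeta f^*=f^*/2$, whence $f^*\equiv0$. The same applies to the defects. Likewise $z_{le}^*x_e\ge z^*_{le}c_l/4C$.

Let $b_e$ be the OR over $l$ of the $z^*_{le}$. Changing one weight at a time, and applying Proposition 4.1 to $G$ minus the ends of that edge, gives
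$$\mathrm M(G;x)\ge\mathrm M\big(G;(b_ex_e)\big)-\eta .$$
Let $a_v$ be the product of $\bar z^*_{le}+z^*_{le}x_e$ over all $l$ and all edges $e$ oriented out of $v$. For $e=uv$ we have $b_ex_e\equiv b_ea_ua_v$. Therefore
$$\mathrm M\big(G;(b_ex_e)\big)\equiv\mathrm M(G;b)\prod_va_v,\qquad \prod_va_v\equiv\prod_l\sum_ez_{le}^*x_e\ge\prod_l\frac{c_l}{4C}.$$
The Kasteleyn matrix with weights $b$ has square $\equiv-I$, so $Z=\mathrm M(G;b)$ satisfies $Z^4\equiv1$. By Proposition 4.1 and Lemma 3.1, $(Z+1)(Z^2+1)\ge\frac14$. Hence $Z\equiv1$.

So the claim holds mod $\eta/g_\sigma$. Multiply by $\omega_\sigma g_\sigma$, sum over $\sigma$, and take $\eta$ small. □

## 5. Choosing the gauge

Let $H$ be $G$ together with a new vertex $o$, joined to all other vertices by edges of weight $1$. Then $H\setminus\{x\}$ has a perfect matching for every $x$. The graph $H$ need not be planar. Let $m$ be its number of edges.

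Given weights $s_e$ on $H$, a *scale* is a function obtained from them by polynomially many operations $+$ and $\wedge$. Reading these operations as maximum and minimum, we form the following scales.

- $\hat s_1,\dots,\hat s_m$ are the weights in decreasing order, computed by a sorting network.
- $U_{uv}$ is the largest minimum weight of a path from $u$ to $v$, computed by the Floyd–Warshall recursion.
- Number the vertices $v_0,\dots,v_n$. For $1\le i\le h$, let $t_i$ be the $2i$th largest of the $n$ quantities $\max_{j<k}U_{v_jv_k}$.

For $i<h$ put
$$q_i=\frac{t_{i+1}}{t_i},\qquad b^{i}_{uv}=p\big(U_{uv}^4,\ t_i^2t_{i+1}^2\big).$$
Let $a_i$ be the output of a Boolean circuit testing whether the bits $b^i_{uv}$ define an equivalence relation with $n+1-2i$ classes, all of odd size.

**Proposition 5.1.** *There are logs $D_v$ such that the weights $s_{uv}=w_{uv}2^{D_u+D_v}$ have the following properties.*

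(i) *We have*
$$s_{uv}\lesssim U_{uv}\lesssim t_1,\qquad U_{ux}\wedge U_{xv}\lesssim U_{uv},\qquad q_i\lesssim1,\qquad \frac{t_i}{U_{uv}}\wedge\frac{U_{uv}}{t_{i+1}}\lesssim1.$$
*Also $\hat s_{k+1}\lesssim\hat s_k$, and every $y$ among the $s_e$ and $\hat s_j$ satisfies $\hat s_m\lesssim y\lesssim\hat s_1$ and $(\hat s_k/y)\wedge(y/\hat s_{k+1})\lesssim1$.*

(ii) *$a_i+q_i\gtrsim1$ for $i<h$.*

(iii) *There are polynomially many families of bits $z_{le}$, $e\in E(G)$, each with a bounded $\varphi_\sigma$ that majorizes its defects and the falsities of its matching clauses, such that*
$$z_{le}\le Cp(s_e,t_l)+\varphi_\sigma .$$
*For small $\varepsilon$, the mean of the $1/(\varphi_\sigma+\varepsilon)$ is at least $2^{n^2+3}$.*

We start with the combinatorics. For $y$ on the edges and $\psi$ on the vertices, put $y^\psi_{uv}=y_{uv}+\psi_u+\psi_v$. We always take $\psi_o=0$.

A *critical order* consists of a total preorder $\trianglerighteq$ on $E(H)$ and, for each vertex $x$, a perfect matching $e(x,1)\trianglerighteq\dots\trianglerighteq e(x,h)$ of $H\setminus\{x\}$. We require that, for every upper set $F$ of the preorder and every $x$, the edges $e(x,l)$ lying in $F$ miss exactly one vertex in each component of $(V(H),F)$. We say that $y$ *fits the order within $\xi$* if $e\trianglerighteq f$ implies $y_f-y_e\le\xi$.

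The next lemma is a form of Edmonds' duality theorem [7], with the canonical dual solution used in [5]. We include a proof to show that it is feasible.

**Lemma 5.2.** *For polynomially bounded integer weights $Y$, the following statements are feasible.*

(a) *There are an integer vector $\psi$ and a critical order that $Y^\psi$ fits within $0$.*

(b) *If $Y$ and $Y^\psi$ each fit some critical order within $\xi$, then $|\psi_x|\le n\xi$ for all $x$.*

*Proof.* (a) Choose perfect matchings $\mu_x$ of all the graphs $H\setminus\{x\}$ so as to maximize their total weight, which is polynomially bounded. Put $\psi_x=Y(\mu_x)-Y(\mu_o)$. For $Y^\psi$ all the $\mu_x$ have the same weight $W$, and no matching with $h$ edges is heavier.

Let $uv$ be a heaviest edge, of weight $t$. Together with the path from $u$ to $v$ in $\mu_u\triangle\mu_v$, it forms an odd cycle $\Gamma$. Let $c(z)$ be the weight of the perfect matching of $\Gamma\setminus\{z\}$. By maximality, $c(z)\le c(u)=c(v)$. For each edge $zz'$ of $\Gamma$, the sum $c(z)+c(z')+Y^\psi_{zz'}$ is the weight of $\Gamma$. So all edges of $\Gamma$ have weight $t$.

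Contract $\Gamma$. A matching of $H/\Gamma$ that misses one vertex lifts to $H$ by adding edges of $\Gamma$. We claim that each vertex of $H/\Gamma$ is missed by such a matching whose lift has weight $W$.

For the contracted vertex, use $\mu_u$. For $x\notin\Gamma$, follow the path of $\mu_x\triangle\mu_u$ from $x$ until it first meets $\Gamma$. It arrives by an edge of $\mu_x$. Switching $\mu_x$ along this segment cannot increase its weight, so switching $\mu_u/\Gamma$ along it does not decrease the weight. This proves the claim.

Repeat until one vertex is left. The successive values of $t$ do not increase. The components of $\{e:Y^\psi_e\ge t\}$ are the sets that have been contracted when the heaviest remaining weight first drops below $t$. Lifting through all the contractions, while leaving $x$ uncovered, gives the required matchings.

(b) In a critical order the components of each upper set $F$ are odd, so no matching has more edges in $F$ than a listed one. Hence, if $Y$ fits the order within $\xi$, a listed matching is within $h\xi$ of the heaviest matching with $h$ edges. Let $\mu_x$ and $\mu_x'$ be the matchings listed by the two orders. Adding
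$$Y(\mu_o)\ge Y(\mu'_x)-h\xi\qquad\text{and}\qquad Y^\psi(\mu'_x)\ge Y^\psi(\mu_o)-h\xi$$
gives $\psi_x\le n\xi$. The other bound is symmetric. □

To apply this lemma to logs of unbounded size, we need to argue by cases. Fix a log $\tau\succeq0$. A *chart* is a log $\kappa\preceq\tau$; it should be thought of as the region where $\kappa$ is large. An *atlas* is a polynomial family of charts with $\max\kappa\succeq\tau$. An inequality $y\le0$ *holds in $\kappa$* if $\min(\kappa,y)\preceq0$.

For a bit $b$ put $\ell(b)=\log(b/\bar b)$. In a given chart, $b$ is *sharp* if $|\ell(b)|\ge\tau$ holds, and *true* if $\ell(b)\ge\tau$ holds. It *implies* an inequality if that inequality holds in $\min(\kappa,\ell(b))$. Boolean constants are represented by $\ell=\pm\tau$. The following rules come from Section 3.

**(C1)** Lemma 3.2 and the remark following it are valid inside a chart: apply $\min(\kappa,\cdot)$ to $F\preceq N\max(F',0)$. By (3.1) we may also take the maximum, and hence the sum, of polynomially many inequalities.

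**(C2)** Circuits preserve sharpness, and feasible consequences of true statements are true. This is Lemma 3.4, with a $\theta$ for which $\log\theta\le-\tau$ holds. A conjunction of boundedly many sharp bits that implies $\tau\le0$ is false.

**(C3)** By (3.1), an inequality holds in $\kappa$ if it is implied by each literal of a true clause. It also holds in $\kappa$ if it holds in $\min(\kappa,\kappa')$ for all $\kappa'$ in an atlas. If $y\le0$ holds in every chart of an atlas, then $\min(\tau,y)\preceq0$.

**(C4) Selection.** Suppose exactly one of the sharp bits $c_i$ is true, and $c_i$ implies $|y_i|\le N\tau$. Put $y=\max_i\min(y_i,N\ell(c_i))$. Then $c_i$ implies $y=y_i$.

**(C5) Merging.** Suppose $|\lambda_\kappa|\le N\tau$ holds in each chart $\kappa$ of an atlas, and put
$$d=\max\Big(-N\tau,\ \max_\kappa\min\big(\lambda_\kappa,\,N(2\kappa-\tau)\big)\Big).$$
Then $|d|\preceq N\tau$. If $|\lambda_\kappa-\Delta|\le\xi$ holds in $\min(\kappa,\kappa')$ for every $\kappa$, then $|d-\Delta|\le\xi$ holds in $\kappa'$. Indeed, for real numbers, a term with $\kappa\le0$ is at most $-N\tau$, every term is at most $\lambda_\kappa$, and a term with $\kappa\ge\tau$ equals $\lambda_\kappa$. Now apply (C1).

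**Lemma 5.3.** *Let $y_1,\dots,y_r$ be logs, and let $L,R$ be polynomial. There is an atlas in each chart of which sharp bits encode polynomially bounded integers $Y_i$ such that, for $|k|\le R$,*
$$Y_i-Y_j\le k\quad\text{implies}\quad L(y_i-y_j)\le(k+2)\tau.\tag{5.1}$$
*Consequently, if $L(y_i-y_j)\le k\tau$ holds and $|k|\le R-3$, then $Y_i-Y_j\le k+2$ is true.*

*Proof.* For $1\le\sigma\le r^2+1$ and $|k|\le r(R+1)$, define bits $A_{ijk}$ by
$$\ell(A_{ijk})=4(r^2+2)\big(k\tau-L(y_i-y_j)\big)-4\sigma\tau .$$
They are sharp in the chart $\kappa_\sigma=\min\big(\tau,\ \min_{ijk}|\ell(A_{ijk})|-\tau\big)$.

For fixed $i,j$, two of these logs with different $\sigma$ differ by a nonzero multiple of $4\tau$. So they cannot both be less than $2\tau$ in absolute value. Lemma 3.3, applied to the logs $\max_k(2\tau-|\ell(A_{ijk})|)$, shows that the $\kappa_\sigma$ form an atlas.

In each chart, $A_{ijk}$ and $A_{jlk'}$ imply $A_{i,l,k+k'}$ whenever the indices are in range, and $A_{iik}$ is false for $k\le0$. Draw an arc of length $k$ for each true $A_{ijk}$ with $|k|\le R+1$. There is then no negative cycle. Shortest paths give integers $Y_i$ such that each such $A_{ijk}$ implies $Y_i-Y_j\le k$.

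If $Y_i-Y_j\le k$, then $A_{j,i,-k-1}$ is false, which gives (5.1). For the last claim, $Y_j-Y_i\le-k-3$ would imply $\tau\le0$. □

**Lemma 5.4.** *Let $\tau_*$ be a sufficiently large polynomial integer. There are logs $D_v$ and $\tau$ with $\tau_*\le\tau\preceq0$, and an atlas in each chart of which sharp bits encode a critical order that $(\log w)^D$ fits within $\tau$. The errors in the statements about this atlas are absolute, that is, bounded by a polynomial independent of $\tau_*$.*

*Proof.* Put $T=m^2+1$ and $L=6000n^3T$. We construct pairs $(D^k,\tau_k)$, $0\le k\le T$, having all these properties except $\tau\preceq0$. Write $y^k=(\log w)^{D^k}$. Start with $D^0=0$, with $\tau_0=\max(\tau_*,\max_{e,f}(y^0_e-y^0_f))$, and with the order in which all edges are equivalent.

*One round.* Write $y=y^k$ and $\tau=\tau_k$. Apply Lemma 5.3 to $y$ with $R=5n(L+2)$. In each new chart $\kappa$, apply Lemma 5.2(a) to $Y$, obtaining $\psi$ and a new critical order. On the intersection with an old chart, $Y$ fits the old order within $L+2$. By Lemma 5.2(b) and (C3), the bit $b$ stating that all $|\psi_x|\le n(L+2)$ is true in $\kappa$, with some error $a$.

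This is the only use of the old atlas, and we can prevent $a$ from propagating. Take $\tau_*\ge2a$. For real numbers, the conditions
$$\min(\kappa,\tau-|\beta|)\le0,\qquad\min(\kappa,\tau-\beta)\le a,\qquad0\le2a\le\tau$$
imply $\min(2\kappa-\tau,\tau-\beta)\le0$. Apply Lemma 3.2 with $\beta=\ell(b)$, treating $a$ as one of the variables. It shows that $b$ is true in the chart $2\kappa-\tau$, with an error independent of $a$. These charts again form an atlas, and we rename them $\kappa$. Thus the errors produced by a round, and so also $a$, have the same absolute bound in every round.

By (5.1), $(Ly)^{\tau\psi}$ fits the new order within $2\tau$; here $\tau\psi_x$ is defined by (C4). Using (C4) for each term, put
$$\lambda_x=\sum_{l=1}^h\big(y_{e(x,l)}-y_{e(o,l)}\big).$$
We claim that, in the chart,
$$\text{if all }|\Delta_v|\le N\tau\text{ and }y^\Delta\text{ fits the new order within }\xi,\text{ then }|\lambda_x-\Delta_x|\le h\xi.\tag{5.2}$$
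The edges $e(x,l)$ and $e(o,l)$ are equivalent, so the corresponding sum for $y^\Delta$ is at most $h\xi$ in absolute value. That sum equals $\lambda_x-\Delta_x$, because every vertex other than $x$ lies on exactly one $e(x,l)$. To verify this in the chart, select $\Delta_v$ or $0$ for each pair $(v,l)$ according to whether $v\in e(x,l)$, and sum in both orders.

Applying (5.2) to $Ly$ gives $|L\lambda_x-\tau\psi_x|\le n\tau$. In particular $|\lambda_x|\le2n\tau$.

Consider the intersection with a second chart, whose data we mark by primes. By the two parts of Lemma 5.3, $Y^{\psi'}$ fits the primed order within $4$. So $|\psi_x-\psi_x'|\le4n$ by Lemma 5.2(b), and $L|\lambda_x-\lambda'_x|\le6n\tau$.

Merge the $\lambda_x$ by (C5) into logs $d_x$ with $|d_x|\preceq2n\tau$, and put $D^{k+1}=D^k+d$. In each chart $|Ld_x-\tau\psi_x|\le7n\tau$ holds, so
$$Ly^{k+1}\ \text{ fits the new order within }30n\tau.\tag{5.3}$$
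Define
$$\tau_{k+1}=\max\Big(\tau_*,\ \max_{\kappa,e,f}\min\big(\kappa,\ \ell(e\trianglerighteq f),\ y^{k+1}_f-y^{k+1}_e\big)\Big).$$
By (5.3), $L\tau_{k+1}\preceq30n\tau$. Also $\tau_{k+1}\preceq\tau$ with absolute error. For real numbers with $\kappa>\tau/2$ and $e\trianglerighteq f$ true, the inner minimum equals its last entry. So the charts $\min(2\kappa-\tau,\tau_{k+1})$ form the required atlas for $(D^{k+1},\tau_{k+1})$.

*Termination.* As in Tardos's method [18], each round is charged to a feature that persists. Put $z_{ef}=|y^T_e-y^T_f|$ and
$$\xi_k=\max_{e,f}\min\big(z_{ef},\ 2\tau_k-20nz_{ef}\big)\succeq0 .$$
We have $L|D_v^T-D_v^{k+1}|\preceq2nT\cdot30n\tau_k$. By (5.3) and the choice of $L$, the vector $20n\,y^T$ fits the order of round $k$ within $\tau_k$. Therefore $y^T$ fits it within $\xi_k$.

Apply (5.2) with $\Delta=D^T-D^k$, followed by (C5). This gives $|D_v^T-D_v^{k+1}|\preceq n\xi_k$. So $y^{k+1}$ fits that order within $5n\xi_k$, and
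$$\tau_{k+1}\preceq5n\xi_k.\tag{5.4}$$
Now let $g_{k,ef}=\min(10nz_{ef}-\tau_{k+1},\ 2\tau_k-20nz_{ef})$. By (5.4), $\tau_T\preceq\tau_{k+1}\preceq5n\max_{e,f}g_{k,ef}$ for every $k<T$. For $k<l$ we have $\tau_l\preceq\tau_{k+1}$, hence $\min(g_{k,ef},g_{l,ef})\preceq0$. There are $m^2$ pairs and $m^2+1$ rounds, so Lemma 3.3 gives $\tau_T\preceq0$. □

*Proof of Proposition 5.1.* Take $D$ and $\tau$ from Lemma 5.4. Apply Lemma 5.3, with $L=1$ and large $R$, to the logs of all the scales defined above, intermediate gates included. Intersect the two atlases.

In each chart, the integers $Y_e$ fit the critical order within $3$. So $Y^*_e=\min_{f\trianglerighteq e}Y_f$ fits it within $0$ and differs from $Y_e$ by at most $3$. Evaluate the scales on $Y^*$ with genuine maxima and minima, and mark the values by stars. By Lemma 5.3, the integers $Y$ respect each gate up to $2$. Hence each of them is within some $N_0$ of the corresponding starred value.

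For any $t$, the number of components of $\{e:Y_e^*\ge t\}$ equals both
$$n+1-\#\{k:\max_{j<k}U^*_{v_jv_k}\ge t\}\qquad\text{and}\qquad n+1-2\,\#\{l:Y^*_{e(o,l)}\ge t\}.$$
Thus $t^*_l=Y^*_{e(o,l)}$, and every $U^*_{uv}$ is one of the $t^*_l$. If $t_i^*>t^*_{i+1}$, the relation $U^*_{uv}\ge t_i^*$ has $n+1-2i$ classes, all odd.

We pass from the charts to global inequalities as follows. If $y\le N\tau$ holds in all charts with absolute error, then $\min(\tau,y-N\tau)\le a$ for an absolute $a$. For $\tau_*>a$ this gives $2^{N\tau-y}\ge2^{-a}-2^{-\tau}\ge2^{-a-1}$. Since $\tau\preceq0$, we get $y\preceq0$.

(i) Each relation is exact for the starred values. By (5.1), its logarithmic form holds in every chart with slack $N\tau$.

(ii) If $t_i^*-t^*_{i+1}\le4N_0+5$, then $-\log q_i\le N\tau$. Otherwise (5.1) shows that the bits $b^i_{uv}$ are sharp and agree with the relation $U^*_{uv}\ge t_i^*$, so $a_i$ is true. Hence $\min(-\log a_i,-\log q_i)\le N\tau$ holds in every chart.

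(iii) In the chart $\kappa$, let $z_{le}$ be the bit stating that $e=e(o,l)$. It implies $\log(t_l/s_e)\le N\tau$. So the required inequalities hold with $\varphi=\Lambda2^{-\max(\kappa,0)}$, for an absolute $\Lambda$. By (3.1), $\bigwedge(\varphi+\varepsilon)\lesssim2^{-\tau_*}+\varepsilon$ with an absolute constant. Take $\tau_*$ large. □

## 6. Condensing the scales

Fix $s$ as in Proposition 5.1. We compare it with a system of weights in which the large gaps have been shortened.

**Lemma 6.1.** *For every $\varepsilon$ there are weights $s'$, with all $s_e'$ and $1/s'_e$ bounded, such that $|p(s'_e,s'_f)-p(s_e,s_f)|\le\varepsilon$ for all $e,f$.*

*Proof.* For $k=1,\dots,m-1$ in turn, let $a,b$ be the current values of $\hat s_k,\hat s_{k+1}$. Apply the map
$$f(y)=y\Big(1+\frac{\eta_ka^2}{ab+y^2}\Big)$$
to the current values of all the $s_e$ and $\hat s_j$. For two such values $y,z$,
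$$|p(f(y),f(z))-p(y,z)|\le\frac{\eta_k\,a^2yz}{(ab+y^2)(ab+z^2)}\lesssim\eta_k .$$
Here we used Lemma 3.2, the relation $b\lesssim a$, and the fact that neither $y$ nor $z$ lies inside the gap, in the sense of Proposition 5.1(i). Also $f(b)\gtrsim\eta_kf(a)$.

The relations in Proposition 5.1(i) are constant lower bounds on values of $p$, or on sums of two such values. So they persist throughout, with halved constants, if the $\eta_k$ are small. If the $\eta_k$ decrease by a sufficiently large fixed factor, the bounds $\hat s_{k+1}\gtrsim\eta_k\hat s_k$ persist as well. At the end all ratios are bounded, and we divide by $\hat s_1$. □

**Lemma 6.2.** *Let $X$ be a bounded skew-symmetric matrix of order $N$, and let $z>0$ and $1/z$ be bounded. Then $\det(zI+X)\gtrsim1$, and the entries of $P_z=z(zI+X)^{-1}$ are at most $2$ in absolute value. For bounded $A$,*
$$|\det(zI+X+zA)|\lesssim\det(zI+X),\tag{6.1}$$
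*with a constant depending only on $N$ and the bound for $A$.*

*Proof.* Suppose first that $P_z$ is bounded. The matrix $2P_z-I$ is orthogonal. If $y$ is one of its entries, then $2(1\mp y)$ equals $(1\mp y)^2$ plus the squares of the other entries in its column. So $|y|\le2$ by Lemma 3.1(a), and the entries of $P_z$ are at most $2$.

If the entries of a matrix $A'$ are at most $1/(4N^2)$ in absolute value, Gaussian elimination shows that $\det(I+A')\ge\frac12$ and that $(I+A')^{-1}$ is bounded. This proves the first two claims when $z$ is large. For $z'=(1-\delta)z$ with $\delta=1/(8N^2)$, we have
$$z'I+X=(zI+X)(I-\delta P_z).$$
So the claims pass from $z$ to $z'$, the bound $2$ being restored each time. Polynomially many steps reach the given $z$. Finally, the ratio of the two determinants in (6.1) is $\det(I+P_zA)$. □

*Proof of Theorem 2.1.* Let $s'$ be given by Lemma 6.1, with $\varepsilon$ to be chosen last. **In this proof, implied constants do not depend on $\varepsilon$.** Call a function of the weights *stable* if it is bounded at both $s$ and $s'$, and its two values differ by at most any prescribed $\eta$ once $\varepsilon$ is small enough. Small polynomials in stable functions are stable. So is the inverse of a stable function that is $\gtrsim1$.

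*Step 1: stable data.* If the pairwise values of $p$ on $a,b,c$ are stable, then so is
$$\frac a{a+b+c}=\frac{S_a}{S_a+S_b+S_c},\qquad S_a=p(a,b)p(a,c)+p(a,b)p(b,c)+p(a,c)p(c,b).$$
Here $S_b,S_c$ are defined symmetrically, and the denominator is $\gtrsim1$ by Lemma 3.2. Hence $p(a+b,c)$ is stable. Taking reciprocals, so is $p(a\wedge b,c)$. By induction, $p(a,b)$ is stable for all scales $a,b$, and $a/b$ is stable whenever $a\lesssim b$ at $s$. Thus Proposition 5.1(i) holds at $s'$ as well.

Put $u=p(U_{xy},t_i)$ and $v=p(t_{i+1},U_{xy})$. Then
$$b^i_{xy}=\frac{u^2\bar v^2}{u^2\bar v^2+v^2\bar u^2},\qquad \bar b^i_{xy}\,\frac{U_{xy}}{t_{i+1}}=\frac{v\bar v\bar u^2}{u^2\bar v^2+v^2\bar u^2}.\tag{6.2}$$
The denominator is $\gtrsim1$ by (i), so both functions are stable. Hence $a_i$ is stable, and (ii) holds at $s'$.

At both $s$ and $s'$, the defects of the $b^i_{xy}$ are $\lesssim q_i^2$ by (i). So $a_i\bar a_i\lesssim q_i^2$. Since $a_i+q_i^2\gtrsim1$ by (ii), we get
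$$\bar a_i\lesssim q_i^2.\tag{6.3}$$

Next, for distinct vertices $u,v$ of $G$, we construct a diagonal matrix $\mu$ such that
$$\mu_u-\mu_v=1/U_{uv},\qquad U_{xy}(\mu_x-\mu_y)\text{ is stable for all }x\ne y.\tag{6.4}$$
Number the vertices of $G$ starting with $u,v$, and put $\mu_u=1/U_{uv}$ and $\mu_v=0$. For $k\ge3$ put $W_k=\sum_{j<k}U_{kj}$ and $\mu_k=\sum_{j<k}U_{kj}\mu_j/W_k$. For $l<k$,
$$U_{kl}(\mu_k-\mu_l)=\sum_{j<k,\ j\ne l}\frac{U_{kj}+U_{kl}}{W_k}\cdot\frac{U_{kj}\wedge U_{kl}}{U_{jl}}\cdot U_{jl}(\mu_j-\mu_l).$$
Both fractions are bounded ratios of scales, so (6.4) follows by induction.

*Step 2: the recursion.* Let $K$ be the Kasteleyn matrix of $G$ with the given weights. Put $X_1=K/t_1$, which is stable. For $i<h$ define
$$P_i=q_i(q_iI+X_i)^{-1},\qquad X_{i+1}=X_i+\tfrac12(P_i^{\mathsf T}-P_i)=X_i\,\frac{(q_i+q_i^2)I-X_i^2}{q_i^2I-X_i^2}.\tag{6.5}$$
Each $X_i$ is skew-symmetric and is a rational function of $K$. Define the polynomial $\chi_i$ by $\chi_i(z^2)=\det(zI+X_i)$, and put
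$$\mathcal D_i=\frac{\chi_i(q_i^2)}{q_i^{\,n-2i}},\qquad \mathcal E_i=\frac{\chi_i(q_i+q_i^2)}{q_i^{\,h-i}},\qquad\gamma_i=\prod_{l<i}\frac{\mathcal E_l}{\mathcal D_l}.$$
The normal form of a real skew-symmetric matrix shows that
$$\operatorname{Pf}X_{i+1}=\operatorname{Pf}X_i\cdot\frac{\chi_i(q_i+q_i^2)}{\chi_i(q_i^2)}.$$
Since $t_1^h\prod_{i<h}q_i^{h-i}=t_1\cdots t_h$, we obtain the identity
$$\mathrm M(G;s)=t_1\cdots t_h\cdot\operatorname{Pf}X_h\cdot\prod_{i<h}\frac{\mathcal D_i}{\mathcal E_i}.\tag{6.6}$$
We will show that every factor on the right is available.

We record two more identities. First, $X_i=g_iK$, where
$$t_ig_i=\prod_{l<i}\big(q_lI+P_l^{\mathsf T}P_l\big),\qquad\det g_i=\gamma_i^2\,\big(t_1\cdots t_i\,t_i^{h-i}\big)^{-2}.\tag{6.7}$$
Second, let $\Omega_i^{uv}=t_i(X_i\mu-\mu X_i)$, with $\mu$ as in (6.4). Then $\Omega_1^{uv}$ is stable, and
$$\Omega^{uv}_{i+1}=q_i\Omega^{uv}_i+\tfrac12\big(P_i^{\mathsf T}\Omega^{uv}_iP_i^{\mathsf T}+P_i\Omega^{uv}_iP_i\big),\qquad X_i(u,v)=-\frac{U_{uv}}{t_i}\,\Omega_i^{uv}(u,v).\tag{6.8}$$

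*Step 3: cancelling the powers of $q_i$.* Fix $i<h$, and write $q=q_i$, $b=b^i$ and $c=n-2i$. Enlarge $X_i$ to a matrix $\hat X$ of order $c(n+1)$ by adding diagonal blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Put $b_{uv}=1$ for the two indices of each added block.

Suppose the test $a_i$ is passed. Then the classes not containing $o$ are $c$ odd subsets of $V(G)$, and an even number of vertices of $G$ remain. Attach these to the first subset, and fill each subset up to size $n+1$ with added blocks. Thus a Boolean circuit computes from $b$ a permutation matrix $\Pi$ that sorts the indices into $c$ consecutive groups of size $n+1$, without separating any pair with $b_{uv}$ true.

Run this circuit on the actual bits, and define
$$B=\Pi^{\mathsf T}\big(\Pi\hat X\Pi^{\mathsf T}\big)_{\rm diag}\,\Pi,\qquad Y=(\hat X-B)/q,$$
where "diag" retains the $c$ diagonal blocks. These blocks are skew-symmetric of odd order. So the skew-symmetric matrix $B$ has corank at least $c$ *identically*, whatever the entries of $\Pi$ are.

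Each entry of $\hat X-B$ has the form $\sum f_{uv}\hat X(u,v)$, where the $f_{uv}$ are small polynomials in $\Pi$. By (6.3) and Lemma 3.4, $f_{uv}b_{uv}\equiv0\pmod{q^2}$. To see this, split into cases according to the positions to which $\Pi$ sends $u$ and $v$.

The function $f_{uv}b_{uv}/q$ is therefore stable. It is bounded, and it differs by $\lesssim\eta$ from $f_{uv}b_{uv}q/(q^2+\eta^2)$, which is stable for each fixed $\eta$.

Split $\hat X(u,v)$ as $b_{uv}\hat X(u,v)+\bar b_{uv}\hat X(u,v)$, and use (6.8) and (6.2) on the second part. This shows that the entries of $B$ and $Y$ are linear combinations, with stable coefficients, of the entries of $\hat X$ and of the $\Omega^{uv}_i$.

Now regard $z$ and $q$ as formal variables. Because $B$ has corank at least $c$, the polynomial $\det(zI+B+qY)$ has no terms of total degree less than $c$ in $z,q$. It is also even in $z$. The adjugate has no terms of degree less than $c-1$. Discarding these vanishing terms, we see that
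$$\hat{\mathcal D}=\frac{\det(qI+\hat X)}{q^c},\qquad\hat{\mathcal E}=\frac{\det(zI+\hat X)\big|_{z^2=q+q^2}}{q^{c/2}},\qquad\hat{\mathcal N}=\frac{\operatorname{adj}(qI+\hat X)}{q^{c-1}}\tag{6.9}$$
are small polynomials in $B$, $Y$ and $q$. The first two differ from $\mathcal D_i$ and $\mathcal E_i$ by powers of $1+q^2$ and $1+q+q^2$. The matrix $P_i$ is a corner of $\hat{\mathcal N}/\hat{\mathcal D}$.

*Step 4: estimates at $s'$.* In this step all functions are evaluated at $s'$. There each $1/q_i$ is bounded, by a constant that depends on $\varepsilon$. So Lemma 6.2 applies successively, and the entries of every $P_i$ are at most $2$ in absolute value. By (6.5), (6.7) and (6.8), the matrices $X_i$, $t_ig_i$, $\Omega_i^{uv}$, $B$ and $Y$ are bounded *independently of $\varepsilon$*.

We first show that
$$\mathcal E_i\gtrsim\mathcal D_i .\tag{6.10}$$
Put $y=q+q^2$. Newton's iteration $z\mapsto(z+y/z)/2$, started at $1+y$, replaces $\delta=z^2-y\ge0$ by $\delta^2/(4y+4\delta)\le\delta/4$. So we can find $z$ with $z^2-y$ nonnegative and as small as we wish. Then $q\le z$ and $q\le z^2$. By Lemma 6.2 we may also ensure that $\det(zI+\hat X)/z^c\le2\hat{\mathcal E}$.

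Write $\det(B+t(I+Y))=t^c\phi(t)$. Then $\phi$ is a polynomial in $t$, and $\phi(q)=\hat{\mathcal D}$. For $1\le k\le c(n+1)+1$,
$$B+kz(I+Y)=zI+\hat X+z\big((k-1)I+(k-q/z)Y\big).$$
So (6.1) gives $|\phi(kz)|\lesssim\hat{\mathcal E}$. Lagrange interpolation at the point $q=(q/z)z$ gives $\hat{\mathcal D}\lesssim\hat{\mathcal E}$. This proves (6.10), and hence $\gamma_i\gtrsim1$ for all $i$.

Next, let $t$ be $0$ or one of the $t_j$. We have $p(s'_e,t_l)\le(s_e'+t)/(t_l+t)$, and $p(s_e,t_l)$ is stable. So Proposition 5.1(iii) supplies the hypotheses of Corollary 4.4, with $x_e=s'_e+t$ and $c_l=t_l+t$. Taking the additive error there small enough, we obtain
$$\mathrm M(G;s'+t)\gtrsim\prod_{l=1}^h(t_l+t).\tag{6.11}$$

Let $K_1$ be the Kasteleyn matrix with unit weights. Then
$$g_i(K+t_{i+1}K_1)=X_i+q_i(t_ig_i)K_1 .$$
By (6.1), (6.7) and (6.11),
$$\det(q_iI+X_i)\gtrsim\det g_i\cdot\mathrm M(G;s'+t_{i+1})^2\gtrsim\gamma_i^2\,q_i^{\,n-2i}.$$
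Thus $\mathcal D_i\gtrsim1$, and $\mathcal E_i\gtrsim1$ by (6.10). Finally, (6.6) and (6.11) with $t=0$ give $\operatorname{Pf}X_h\gtrsim\gamma_h\gtrsim1$.

*Step 5: return to $s$.* We show by induction on $i$ that $X_i$ and the $\Omega_i^{uv}$ are stable. This holds for $i=1$. If it holds for $i$, then by Step 3 so are $B$, $Y$ and the three quantities in (6.9). Since $\hat{\mathcal D}$ and $\hat{\mathcal E}$ are $\gtrsim1$ at $s'$, they are also $\gtrsim1$ at $s$. Hence $P_i$ is stable, and (6.5) and (6.8) complete the induction.

Each of the fewer than $h$ steps multiplies the discrepancy between $s$ and $s'$ by a factor $\Lambda$ independent of $\varepsilon$. So one choice $\varepsilon=2^{-k}$, with $k$ polynomial, suffices for all steps.

It follows that $\mathcal D_i$, $\mathcal E_i$ and $\operatorname{Pf}X_h$ are $\gtrsim1$ at $s$. In particular they are available. By (6.6), so is
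$$\mathrm M(G)=\mathrm M(G;s)\prod_{v\in V(G)}2^{-D_v}.$$
The construction has used polynomially many gates. □
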